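\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\Rs}{\mathbb R^d\setminus\{0\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Approximation of Fourier multipliers by measures]{On the approximation by measures of Fourier multipliers on the homogeneous Sobolev spaces $\dot W^l_1(\R^d)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every Fourier multiplier on $\dot W^l_1(\R^d)$ acts on the derivatives of order $l$ as a convolution with a matrix of bounded measures, up to an error whose symbol is uniformly smaller than any given $\eps$. The norms of the measures are bounded in terms of $d$, $l$, $\eps$ and the norm of the multiplier, and $\eps=0$ is impossible. In particular the multipliers, which were known to be continuous, are uniformly continuous. The approximation theorem holds with any homogeneous system of differential operators in place of the gradient. Its local version holds for all anisotropically homogeneous systems, and it proves the conjecture of Kazaniecki, Stolyarov and Wojciechowski on anisotropic Ornstein non-inequalities.
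\end{abstract}

\maketitle

\section{Introduction}

This paper concerns translation invariant operators on the space $\dot W^l_1(\R^d)$, $d\ge2$, $l\ge 1$, whose seminorm is $\sum_{|\alpha|=l}\|\partial^\alpha f\|_1$. A bounded function $m$ is a multiplier on this space if $T_mf=\mathscr F^{-1}(m\hat f)$ is bounded in this seminorm on Schwartz functions. The multipliers on $L^1$ are the Fourier transforms of bounded measures. On $\dot W^1_1$ there are others \cite{Po}, and one would like to know how far from measures they can be.

Bonami and Poornima \cite{BP} deduced from Ornstein's non-inequality \cite{Or} that a multiplier homogeneous of degree zero is constant. Kazaniecki and Wojciechowski \cite{KW} proved that all multipliers on $\dot W^1_1(\R^d)$ are continuous, and Curc\u a \cite{Cu} extended their theorem to $\dot W^l_1$ and $\dot W^l_\infty$. As for the behaviour at infinity, Curc\u a and Wojciechowski \cite{CW} recently obtained a Wiener type theorem on averages of multipliers of the inhomogeneous spaces over large balls. For the uniform norm there is a structural explanation of such facts, which goes back to de Leeuw and Mirkil \cite{dLM}: by the Hahn--Banach theorem, $\nabla^lT_mf=\mu*\nabla^lf$ for a matrix of measures $\mu$. Our aim is to find the counterpart of this formula for the integral norm. The formula itself turns out to be false, but it is true up to an arbitrarily small uniform error in the symbol.

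The proof has three parts. First, if the approximation fails, we select a lacunary sequence of finite sets of frequencies which witness the failure and which cannot be told apart by the measures attached to the earlier sets. Second, we pass to weak limits of characters, as in the theory of generalized characters (see \cite{GM}), and get an inequality for martingales on tori whose Fourier coefficients are damped by powers of a complex number. Third, we use Riesz products to remove the directions of the martingale from this inequality one at a time. Riesz products were applied to multipliers on $\dot W^1_1$ in \cite{KW}, and our lower estimates for them are relatives of those in \cite{Wo,La}. The removal of directions is modelled on the induction in the proof of Ornstein's theorem by Kirchheim and Kristensen \cite{KK}. None of these results is assumed below.

We use the following notation.
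\begin{itemize}
\item[$\cdot$] $\hat f(\xi)=\int e^{-i\ip x\xi}f(x)\,dx$, and likewise for measures.
\item[$\cdot$] $B$ is the algebra of Fourier transforms of bounded measures on $\R^d$, with $\|\hat\mu\|_B=\|\mu\|$. The same symbol is used for vector valued functions.
\item[$\cdot$] $\T=\R/2\pi\mathbb Z$ has the normalized Haar measure, and $\D$ is the \emph{closed} unit disc.
\item[$\cdot$] $U$ and $E$ are finite dimensional complex Hilbert spaces, $N=\dim E$, and inner products are linear in the first variable.
\item[$\cdot$] $C$ is a constant that need not be the same at each occurrence.
\end{itemize}

\begin{theorem}\label{main}
Let $d\ge2$, $l\ge1$ and $\eps>0$. There is $C=C(d,l,\eps)$ such that for every multiplier $m$ of norm at most one on $\dot W^l_1(\R^d)$ there are measures $\mu_{\alpha\beta}$ with $\|\mu_{\alpha\beta}\|\le C$ and
\begin{equation}\label{approx}
\Big|\xi^\alpha m(\xi)-\sum_{|\beta|=l}\hat\mu_{\alpha\beta}(\xi)\,\xi^\beta\Big|\le\eps|\xi|^l,\qquad |\alpha|=l,\quad \xi\ne0 .
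\end{equation}
Moreover, $m$ is uniformly continuous on $\R^d$.
\end{theorem}

The gradient plays no special role here. Fix positive numbers $\gamma_1,\dots,\gamma_d,l$ and put $\delta_t\xi=(t^{\gamma_1}\xi_1,\dots,t^{\gamma_d}\xi_d)$. For $\xi\neq0$ let $\rho(\xi)$ be the unique $t>0$ with $|\delta_{1/t}\xi|=1$. The function $\rho$ is smooth and even, and $\rho(\delta_t\xi)=t\rho(\xi)$. In the isotropic case, when all $\gamma_j=1$, we have $\rho(\xi)=|\xi|$. Throughout the paper
\begin{equation}\label{defA}
A(\xi)=\sum_{\ip\alpha\gamma=l}A_\alpha\xi^\alpha,\qquad A_\alpha:U\to E\ \text{ linear}.
\end{equation}
No ellipticity or rank condition is imposed. We denote by $\mathscr M(A)$ the space of locally integrable functions $m:\Rs\to U^*$ such that
\[
\|T_mf\|_1\le C\|T_Af\|_1\qquad\text{whenever }\hat f\in C_c^\infty(\Rs;U),
\]
and by $\|m\|_A$ the best constant. Since $m\hat f$ is the transform of an integrable function, $m$ has a representative continuous on $\Rs$, which we always use.

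\begin{theorem}\label{global}
Suppose that $A$ is even or odd, as it always is in the isotropic case. For every $\eps>0$ there is $C(A,\eps)$ such that whenever $\|m\|_A\le1$, some $E^*$-valued measure $\mu$ with $\|\mu\|\le C(A,\eps)$ satisfies
\[
|m(\xi)-\hat\mu(\xi)A(\xi)|\le\eps\rho(\xi)^l,\qquad\xi\ne0 .
\]
\end{theorem}

Conversely, every function $\hat\mu A$ belongs to $\mathscr M(A)$. Thus Theorem \ref{global} identifies the closure of $\mathscr M(A)$ in the norm $\sup|m|/\rho^l$. At the origin the parity assumption is not needed.

\begin{theorem}\label{local}
Let $A$ be any symbol of the form \eqref{defA} and let $m\in\mathscr M(A)$. There is $L\in E^*$ such that for every $\eps>0$ the inequality
\[
|m(\xi)u-LA(\xi)u|\le\eps|A(\xi)u|,\qquad u\in U,
\]
holds for all sufficiently small $\xi\ne0$.
\end{theorem}

\begin{corollary}\label{cor}
Let $A$ be any symbol of the form \eqref{defA}.
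\begin{enumerate}
\item[(a)] If $m\in\mathscr M(A)$ and $m(\delta_t\xi)=t^lm(\xi)$ for all $t>0$, then $m=LA$ for some $L\in E^*$. In particular, let $P_0,\dots,P_N$ be linear combinations of the derivatives $\partial^\alpha$ with $\ip\alpha\gamma=l$. If $\|P_0f\|_1\le C\sum_{j=1}^N\|P_jf\|_1$ for $f\in C_c^\infty(\R^d)$, then $P_0$ is a linear combination of $P_1,\dots,P_N$.
\item[(b)] Let $d\ge2$, $U=\C$ and $A(\xi)\ne0$ for $\xi\ne0$. If $m$ is scalar and the coordinates of $mA$ belong to $\mathscr M(A)$, then $m$ extends to a bounded continuous function on $\R^d$.
\end{enumerate}
\end{corollary}

The second assertion of (a) is Conjecture 1 of Kazaniecki, Stolyarov and Wojciechowski \cite{KSW}. They proved it when the orders of all the derivatives involved have the same parity; some other cases, for monomials, are in \cite{KW2}. Part (b) extends the theorem of \cite{KW} to anisotropic homogeneous Sobolev spaces.

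The next proposition rules out three natural improvements.

\begin{proposition}\label{sharp}
Let $d\ge2$ and $l\ge1$ be integers.
\begin{enumerate}
\item[(a)] There is a multiplier on $\dot W^l_1(\R^d)$ for which no bounded measures satisfy \eqref{approx} with $\eps=0$.
\item[(b)] There is a multiplier on $\dot W^l_1(\R^d)$ which is not a uniform limit of functions from $B$. So the matrix $(\mu_{\alpha\beta})$ cannot be taken scalar.
\item[(c)] For $A(\xi)=(\xi_1^2,\xi_2)$ on $\R^2$ the conclusion of Theorem \ref{global} fails, even with no bound on $\|\mu\|$.
\end{enumerate}
\end{proposition}

The constant $C(A,\eps)$ comes from a compactness argument, and we have no explicit estimate for it.

Besides standard facts, we use two classical theorems. By Helly's theorem, a family of compact convex subsets of $\R^n$ has a common point if every $n+1$ of them do. For Proposition \ref{sharp}(c) only, we need that a function $\psi$ with $|\psi^{(k)}(s)|\le C|s|^{-k}$, $k=0,1,2$, is a multiplier on the Hardy space $H^1(\R)$ \cite[Chapter VII]{St}.

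Section 2 derives the theorems from four lemmas. Their proofs, and the examples for Proposition \ref{sharp}, are collected in the Appendix.

\section{Proof of the main theorems}

For $m\in\mathscr M(A)$ we write
\[
a=A/\rho^l,\qquad b=m/\rho^l,\qquad a_*=\sup|a|<\infty .
\]
Note that $a\circ\delta_t=a$.

\begin{lemma}\label{basic}
Let $\|m\|_A\le1$.
\begin{enumerate}
\item[(a)] $|b(\xi)u|\le|a(\xi)u|$ for $\xi\ne0$ and $u\in U$. Hence $b(\xi)=L_\xi a(\xi)$ for some $L_\xi\in E^*$ with $|L_\xi|\le1$.
\item[(b)] If $\theta\in C_c^\infty(\Rs)$ and $t>0$, then the norms of $(\theta\circ\delta_{1/t})a$ and $(\theta\circ\delta_{1/t})b$ in $B$ are bounded in terms of $\theta$ and $A$ only.
\end{enumerate}
\end{lemma}

The next lemma is a transference of de Leeuw type. Let $\Lambda_n=\{-1,0,1\}^n\setminus\{0\}$.

\begin{lemma}\label{transfer}
For $J=1,2,\dots$ let $\xi_{1,J},\dots,\xi_{n,J}\in\Rs$ be such that $\rho(\xi_{k-1,J})/\rho(\xi_{k,J})\to0$ as $J\to\infty$, for $1<k\le n$. Put $\eta_{\zeta,J}=\sum_k\zeta_k\xi_{k,J}$ for $\zeta\in\Lambda_n$.
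\begin{enumerate}
\item[(a)] If $\zeta_k$ is the last nonzero coordinate of $\zeta$, then $\rho(\eta_{\zeta,J})/\rho(\xi_{k,J})\to1$ and $a(\eta_{\zeta,J})-a(\zeta_k\xi_{k,J})\to0$.
\item[(b)] Let $\|m_J\|_A\le1$, $b_J=m_J/\rho^l$ and $u_{\zeta,J}\in U$. If $a(\eta_{\zeta,J})u_{\zeta,J}\to v_\zeta$ and $b_J(\eta_{\zeta,J})u_{\zeta,J}\to h_\zeta$ for every $\zeta\in\Lambda_n$, then
\[
\Big\|\sum_\zeta h_\zeta e^{i\ip\zeta t}\Big\|_{L^1(\T^n)}\le\Big\|\sum_\zeta v_\zeta e^{i\ip\zeta t}\Big\|_{L^1(\T^n;E)} .
\]
\end{enumerate}
\end{lemma}

We now describe the inequalities on tori to which the problem will be reduced. Let $\mathcal P_n$ be the space of trigonometric polynomials on $\T^n$ with spectrum in $\{-1,0,1\}^n$, with $\mathcal P_0=\C$. For $z\in\D$ put $z^+=z$ and $z^-=\bar z$. Define a linear operator $Q_z$ on $\mathcal P_n$ by
\[
Q_ze^{i\ip\zeta t}=z^{[\zeta]}e^{i\ip\zeta t},\qquad z^{[\zeta]}=z^{\#\{j:\,\zeta_j=1\}}\,\bar z^{\#\{j:\,\zeta_j=-1\}}.
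\]
It is multiplicative on products of polynomials in disjoint sets of variables, and $Q_1$ is the identity.

Let $\nu$ be a finite positive Borel measure on $\D$. A \emph{step} is an element $(v^+,h^+;v^-,h^-)$ of $(E\times L^1(\nu))^2$, written briefly $(v^\pm,h^\pm)$. It is \emph{balanced} if $v^+=v^-$ and $|v^+|=1$. Let $\mathcal S$ be a nonempty set of steps. An \emph{$\mathcal S$-pair} $(F,G)$ is given by
\begin{equation}\label{pair}
F=\sum_{k=1}^n\sum_\pm v_k^\pm e^{\pm it_k}P_k^\pm,\qquad
G_z=\sum_{k=1}^n\sum_\pm h_k^\pm(z)e^{\pm it_k}Q_zP_k^\pm,
\end{equation}
where $n\ge1$, $(v_k^\pm,h_k^\pm)\in\mathcal S$, and $P_k^\pm\in\mathcal P_{k-1}$ are functions of $t_1,\dots,t_{k-1}$. We call $\mathcal S$ \emph{admissible} if every $\mathcal S$-pair satisfies
\[
\int_\D\|G_z\|_1\,d\nu(z)\le\|F\|_1 .
\]
The norm closure of an admissible set is admissible. Taking $n=1$, we see that each step of an admissible set satisfies
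\begin{equation}\label{onestep}
\|h^\pm\|_{L^1(\nu)}\le|v^\pm|.
\end{equation}

\begin{lemma}\label{weak}
If $\|\int G_z\,d\nu(z)\|_1\le\|F\|_1$ for all $\mathcal S$-pairs, then $\mathcal S$ is admissible.
\end{lemma}

The main lemma says that the direction of a balanced step can be removed with no loss in the constant.

\begin{lemma}\label{remove}
Let $\mathcal S$ be admissible and let $(v_0,h_0^+;v_0,h_0^-)\in\mathcal S$ be balanced.
\begin{enumerate}
\item[(a)] There is $g$ with $\|g\|_{L^1(\nu)}\le1$ such that $h_0^\pm(z)=z^\pm g(z)$ for $\nu$-a.e. $z$.
\item[(b)] If $\nu(\{0\})=0$, then the set of steps
\[
\big(v^\pm-\ip{v^\pm}{v_0}v_0,\ h^\pm-\ip{v^\pm}{v_0}z^\pm g\big),\qquad(v^\pm,h^\pm)\in\mathcal S,
\]
is admissible.
\end{enumerate}
\end{lemma}

\begin{corollary}\label{reduce}
Let $\mathcal S$ be admissible and $\nu(\{0\})=0$. There are an orthogonal projection $\Pi$ in $E$ and a linear map $\mathcal L:E\to L^1(\nu)$ of norm at most $\sqrt N$ such that
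\[
\mathcal S'=\{(\Pi v^\pm,\ h^\pm-z^\pm\mathcal Lv^\pm):(v^\pm,h^\pm)\in\mathcal S\}
\]
is admissible and its closure contains no balanced step.
\end{corollary}

\begin{proof}
Consider orthonormal vectors $v_1,\dots,v_r$ and functions $g_1,\dots,g_r$ in the unit ball of $L^1(\nu)$ for which $\mathcal S'$ is admissible, where $\Pi v=v-\sum\ip v{v_j}v_j$ and $\mathcal Lv=\sum\ip v{v_j}g_j$. The empty system has this property. Take such a system with $r$ maximal. If the closure of $\mathcal S'$ contained a balanced step, its vector would lie in the range of $\Pi$. Lemma \ref{remove}, applied to this closure, would then produce a longer system.
\end{proof}

\subsection{Proof of Theorem \ref{local}}

Assume that $\|m\|_A\le1$. Let $\nu$ be the unit mass at $z=1$, so that $L^1(\nu)=\C$. Let $\mathcal S$ consist of the limits of all convergent sequences
\begin{equation}\label{cluster}
\big(a(\pm\xi_j)u_j^\pm,\ b(\pm\xi_j)u_j^\pm\big),\qquad 0\ne\xi_j\to0,\quad u_j^\pm\in U .
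\end{equation}

We check that $\mathcal S$ is admissible. Fix a pair \eqref{pair} and $J\ge1$. For $k=n,n-1,\dots,1$, in this order, choose $\xi_k$ and $u_k^\pm$ so that the expression in \eqref{cluster} is within $1/J$ of the $k$-th step. By continuity there is $r_k>0$ such that it stays within $2/J$ when $\pm\xi_k$ are moved by less than $r_k$. Since $\xi_k$ may be taken arbitrarily small, for $k<n$ we can also require $|\xi_k|<\min_{j>k}r_j/n$ and $\rho(\xi_k)<\rho(\xi_{k+1})/J$. If the last nonzero coordinate of $\zeta$ is $\zeta_k=\pm1$, put $u_{\zeta,J}=\widehat{P_k^\pm}(\zeta_1,\dots,\zeta_{k-1})u_k^\pm$. Lemma \ref{transfer}(b) gives $\|G_1\|_1\le\|F\|_1$, as required.

Take $\Pi$, $L=\mathcal L\in E^*$ and $\mathcal S'$ from Corollary \ref{reduce}. We claim that $\Pi A\equiv0$. Otherwise fix $u$ such that the vectors $\Pi A_\alpha u$ are not all zero. Choose $w\in(0,\infty)^d$ for which the numbers $\ip\alpha w$ are distinct. Let $\beta$ minimize $\ip\alpha w$ among the $\alpha$ with $\Pi A_\alpha u\ne0$, and normalize $u$ so that $v_0=\Pi A_\beta u$ is a unit vector. Put
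\[
\xi(t)=(t^{w_1},\dots,t^{w_d}),\qquad v_t^\pm=(\pm1)^{|\beta|}t^{-\ip\beta w}A(\pm\xi(t))u .
\]
Then $\Pi v_t^\pm\to v_0$ for both signs as $t\to0^+$. For fixed $t$, use the points $\xi_j=\delta_{1/j}\xi(t)$ in \eqref{cluster}, with $u_j^\pm$ suitable multiples of $u$ independent of $j$. As $a$ is invariant under dilations and $b$ is bounded, a subsequence converges to a step of $\mathcal S$ with vectors $v_t^\pm$. So $\mathcal S'$ contains a step with vectors $\Pi v_t^\pm$. By \eqref{onestep}, applied to $\mathcal S'$, its scalar components stay bounded as $t\to0^+$. Hence the closure of $\mathcal S'$ contains a balanced step. This contradiction proves the claim.

Thus all vectors in $\mathcal S'$ vanish, and \eqref{onestep} gives $h^\pm=Lv^\pm$ for every step of $\mathcal S$. Suppose that the theorem fails for this $L$. By Lemma \ref{basic}(a) there are then $\eps>0$, $\xi_j\to0$ and $u_j$ with
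\[
|a(\xi_j)u_j|=1,\qquad|b(\xi_j)u_j|\le1,\qquad|b(\xi_j)u_j-La(\xi_j)u_j|>\eps .
\]
With $u_j^+=u_j$ and $u_j^-=0$, a subsequence of \eqref{cluster} converges to a step with $h^+\ne Lv^+$, which is impossible. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
(a) Apply Theorem \ref{local} at $\delta_t\xi$, divide by $t^l$ and let $t\to0$. For the second assertion let $m$ be the symbol of $P_0$ and $A$ the symbol of $(P_1,\dots,P_N)$. The assumed inequality extends by density to Schwartz functions, so $m\in\mathscr M(A)$.

(b) Here $|a|$ is bounded below. So $m$ is continuous on $\Rs$, and it is bounded by Lemma \ref{basic}(a). Theorem \ref{local}, applied to each coordinate, gives a linear map $L:E\to E$ with $m(\xi)a(\xi)-La(\xi)\to0$ as $\xi\to0$. Taking $\xi=\delta_t\omega$ we see that $a(\omega)$ is an eigenvector of $L$ for every $\omega$ in the unit sphere. Its eigenvalue depends continuously on $\omega$ and takes finitely many values. The sphere is connected, so the eigenvalue is a constant $c$. Therefore $m(\xi)\to c$ as $\xi\to0$.
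\end{proof}

\subsection{Proof of Theorem \ref{global}}

Let $A(-\xi)=\varsigma A(\xi)$, $\varsigma\in\{1,-1\}$, and fix $\eps>0$. Given $m$, call a set $X\subset\Rs$ \emph{good} if there is $L\in E^*$ such that
\[
|L|\le\sqrt N,\qquad|b(\xi)-La(\xi)|\le\eps\quad\text{for }\xi\in X,
\]
and \emph{bad} otherwise. By Helly's theorem each bad set contains a bad $q$-tuple, where $q=2N+1$ and repetitions are allowed. The oscillation of a function on $X$ is the diameter of the image of $X$.

\begin{proposition}\label{cells}
There is $n_0=n_0(A,\eps)$ with the following property. If $\|m\|_A\le1$ and $K\subset\Rs$ is compact, then there are $\varphi_1,\dots,\varphi_{n_0}$ in the unit ball of $B$ such that every subset of $K$ on which each $\varphi_j$ has oscillation at most $1/n_0$ is good.
\end{proposition}

Let us first deduce the theorem. Fix a finite continuous partition of unity $(\Psi_s)$ on $\D^{n_0}$ with supports of diameter at most $1/n_0$. Fix also polynomials $\widetilde\Psi_s$ in the coordinates and their conjugates such that $\sqrt Na_*\sum_s|\Psi_s-\widetilde\Psi_s|\le\eps$ on $\D^{n_0}$. Given $m$ and $K$, put $\Phi=(\varphi_1,\dots,\varphi_{n_0})$. Each set $K\cap\Phi^{-1}(\operatorname{supp}\Psi_s)$ is good, with some functional $L_s$. Hence $|b-\sum_s(\Psi_s\circ\Phi)L_sa|\le\eps$ on $K$. Since $B$ is a Banach algebra on which conjugation is isometric,
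\[
\sum_s(\widetilde\Psi_s\circ\Phi)L_s=\hat\mu_K,\qquad\|\mu_K\|\le C(A,\eps),\qquad|b-\hat\mu_Ka|\le2\eps\ \text{ on }K .
\]
Let $K$ run through $\{1/j\le|\xi|\le j\}$ and let $\mu$ be a weak* limit of a subsequence of the $\mu_K$. The transforms converge to $\hat\mu$ weak* in $L^\infty$. So $|b-\hat\mu a|\le2\eps$ almost everywhere, and by continuity everywhere on $\Rs$. This is Theorem \ref{global}, with $2\eps$ in place of $\eps$.

\begin{proof}[Proof of Proposition \ref{cells}]
Suppose that it is false. Then for every $n_0$ there are $m$ with $\|m\|_A\le1$ and a compact set $K\subset\Rs$ such that
\begin{enumerate}
\item[$(*)$] given any $n_0$ functions in the unit ball of $B$, the set $K$ contains a bad $q$-tuple on which each of them has oscillation at most $1/n_0$.
\end{enumerate}

\emph{Step 1. Selection of frequencies.} Fix $\theta\in C_c^\infty(\Rs)$ equal to $1$ on $\{1/2\le\rho\le2\}$. For every $J\ge2$ we shall find $m$ with $\|m\|_A\le1$ and bad tuples $X_j=(\xi_j^1,\dots,\xi_j^q)$, $1\le j\le J$, which satisfy the two conditions below. We write $b_j^p=(\theta\circ\delta_{1/\rho(\xi_j^p)})\,b$.
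\begin{enumerate}
\item[A.] $\max_p\rho(\xi_{j+1}^p)\le J^{-1}\min_p\rho(\xi_j^p)$ for $j<J$.
\item[B.] Let $j<k\le J$, $1\le p\le q$, and let $\eta$ be a combination of the entries of $X_1,\dots,X_{k-1}$ with integer coefficients of modulus at most $J$. Then $b_j^p(\eta+\cdot)$ has oscillation at most $1/J$ on $X_k$.
\end{enumerate}

Put $\eps'=\min\{1/J,\ \eps/(2+2a_*)\}$. Fix $\psi\in C_c^\infty(\Rs)$ equal to $1$ on $\{1/J\le\rho\le3\}$. Fix also $\tilde\psi\in C_c^\infty(\R^d)$ equal to $1$ on $\{\rho\le2\}$ and to $0$ on $\{\rho\ge3\}$. Together with the tuples we construct finite families $\emptyset=\mathcal F_1\subset\mathcal F_2\subset\dots\subset\mathcal F_J$ of scalar or vector valued functions in $B$.

Given $\mathcal F_k$, consider all bad $q$-tuples in $K$ on which every member of $\mathcal F_k$ has oscillation at most $\eps'$. Choose $X_k$ among them so that $r_k=\min_p\rho(\xi_k^p)$ exceeds half of the supremum of its possible values. Put $\psi_k=\psi\circ\delta_{1/r_k}$ and $\tilde\psi_k=\tilde\psi\circ\delta_{1/r_k}$. To obtain $\mathcal F_{k+1}$, add to $\mathcal F_k$ the functions
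\[
\tilde\psi_k,\quad\psi_k,\quad\psi_ka,\quad\psi_kb,
\]
and all the functions whose oscillation on $X_{k+1}$ appears in condition B. By Lemma \ref{basic}(b), the number and the norms of all these functions are bounded independently of $m$ and $K$. We take $m$ and $K$ satisfying $(*)$ with $n_0$ large in terms of these bounds and $\eps'$. Then $(*)$, applied to the normalized coordinates of the members of $\mathcal F_k$, shows that there is a tuple to choose at each of the $J$ stages.

Condition B holds by construction. To check A, note that $X_{k+1}$ was a candidate when $X_k$ was chosen, so $r_{k+1}<2r_k$. Thus $\tilde\psi_k=1$ at some point of $X_{k+1}$, and $\tilde\psi_k\ne0$ at all of them. Hence $\rho<3r_k$ on $X_{k+1}$. Suppose that $\rho(\xi)>r_k/J$ for some $\xi\in X_{k+1}$. Then $\psi_k(\xi)=1$, and for every $\xi'\in X_{k+1}$
\[
|a(\xi')-a(\xi)|\le|1-\psi_k(\xi')|\,|a(\xi')|+|(\psi_ka)(\xi')-(\psi_ka)(\xi)|\le(a_*+1)\eps'\le\eps/2 .
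\]
The same estimate holds for $b$. The functional $L_\xi$ of Lemma \ref{basic}(a) then shows that $X_{k+1}$ is good, which it is not. This proves A.

\emph{Step 2. Passage to the limit.} The objects $b$, $\xi_j^p$, $b_j^p$ depend on $J$, which we suppress in the notation. Let $\mathbb G$ be the product of unit circles indexed by $\mathbb N\times\{1,\dots,q\}$, with coordinate functions $\omega_k^p$. Its characters are the monomials $\omega^\kappa$, where $\kappa=(\kappa_k^p)$ is a finitely supported array of integers. Map $\R^d$ to $\mathbb G$ by sending $y$ to the point with coordinates $e^{-i\ip{\xi_k^p}y}$ for $k\le J$ and $1$ for $k>J$.

For $j\le J$, the function $b_j^p(\pm\xi_j^p+\cdot)$ is the transform of a $U^*$-valued measure of norm at most $C(\theta,A)$. Consider the image of this measure on $\mathbb G$. Along a diagonal subsequence of $J$, for all $j,p$ and both signs, these images converge weak* to measures $\sigma_j^{p,\pm}$, and $a(\xi_j^p)$ converges to some $a_j^p$. We have
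\begin{equation}\label{moments}
\int\omega^\kappa\,d\sigma_j^{p,\pm}=\lim_Jb_j^p\Big(\pm\xi_j^p+\sum_{k,p'}\kappa_k^{p'}\xi_k^{p'}\Big).
\end{equation}
For fixed $j$ and $\kappa$ and all sufficiently large $k$, condition B gives
\begin{equation}\label{same}
\int\omega^\kappa\,(\omega_k^{p'}-\omega_k^{p''})\,d\sigma_j^{p,\pm}=0\qquad\text{for all }p,p',p''.
\end{equation}

Let $\sigma=\sum_{j,p,\pm}2^{-j}|\sigma_j^{p,\pm}|$. As $L^1(\sigma)$ is separable, there is an infinite set $I\subset\mathbb N$ such that for each $p$ the sequence $(\omega_k^p)_{k\in I}$ has a weak* limit $\chi^p$ in $L^\infty(\sigma)$. By \eqref{same}, all Fourier coefficients of the measures $(\chi^{p'}-\chi^{p''})\sigma_j^{p,\pm}$ vanish. Hence $\chi^1,\dots,\chi^q$ agree $\sigma$-a.e. with a single Borel function $\chi:\mathbb G\to\D$. After thinning $I$ we may assume that, as $j\to\infty$ in $I$, the images of $\sigma_j^{p,\pm}$ under $\chi$ converge weak* to measures $\nu^{p,\pm}$ on $\D$, and that $a_j^p\to a^p$.

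Fix $n$ and $p_1,\dots,p_n\in\{1,\dots,q\}$. For $j_1>\dots>j_n$ in $I$, the frequencies $\xi_{k,J}=\xi_{j_k}^{p_k}$ satisfy the assumption of Lemma \ref{transfer}, by condition A. Let $\zeta\in\Lambda_n$ have last nonzero coordinate $\zeta_k=\pm1$, and put $\zeta'=(\zeta_1,\dots,\zeta_{k-1})$. By Lemma \ref{transfer}(a), $b=b_{j_k}^{p_k}$ at $\eta_{\zeta,J}$ for large $J$. So \eqref{moments} gives
\[
\lim_Jb(\eta_{\zeta,J})=\int\prod_{s<k}(\omega_{j_s}^{p_s})^{\zeta_s}\,d\sigma_{j_k}^{p_k,\pm}.
\]
Now let $j_1\to\infty$ in $I$, then $j_2\to\infty$, and so on. Each of the first $k-1$ limits replaces one factor by $\chi$, $\bar\chi$ or $1$. Therefore
\begin{equation}\label{iterated}
\lim_{j_n}\cdots\lim_{j_1}\lim_Jb(\eta_{\zeta,J})=\int_\D z^{[\zeta']}\,d\nu^{p_k,\pm}(z).
\end{equation}
The same iterated limit of $a(\eta_{\zeta,J})$ is $a^{p_k}$ if $\zeta_k=1$, and $\varsigma a^{p_k}$ if $\zeta_k=-1$.

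\emph{Step 3. Removal of directions.} Put $\nu=\sum_{p,\pm}|\nu^{p,\pm}|$ and $H^{p,\pm}=d\nu^{p,\pm}/d\nu$. Let
\[
\mathcal S=\{(a^pu,\ H^{p,+}u;\ a^pu,\ \varsigma H^{p,-}u):1\le p\le q,\ u\in U\}.
\]
Consider an $\mathcal S$-pair \eqref{pair} whose $k$-th step is given by $p_k$ and $u_k$. Apply Lemma \ref{transfer}(b) to the frequencies above, with $u_{\zeta,J}=\widehat{P_k^+}(\zeta')u_k$ if $\zeta_k=1$ and $u_{\zeta,J}=\varsigma\widehat{P_k^-}(\zeta')u_k$ if $\zeta_k=-1$. Only finitely many coefficients are involved, so we may take the limits in $j_1,\dots,j_n$. By \eqref{iterated} the result is $\|\int G_z\,d\nu\|_1\le\|F\|_1$. By Lemma \ref{weak}, $\mathcal S$ is admissible.

The set $\mathcal S$ is invariant under multiplication by scalars, and all its steps have $v^+=v^-$. If $\nu$ has an atom at $0$, then by Lemma \ref{remove}(a) and \eqref{onestep} all the functions $h^\pm$ vanish there. We may therefore delete this atom and apply Corollary \ref{reduce}. The set $\mathcal S'$ is again invariant under multiplication by scalars, with $v^+=v^-$ in each step. It has no balanced step, so all its vectors are zero. By \eqref{onestep}, $H^{p,+}u=z\,\mathcal La^pu$ for all $p$ and $u$.

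Put $Lv=\int z\,(\mathcal Lv)(z)\,d\nu(z)$. Then $|L|\le\sqrt N$, and \eqref{iterated} with $n=1$ gives
\[
\lim_j\lim_J\big(b(\xi_j^p)-La(\xi_j^p)\big)=\nu^{p,+}(\D)-La^p=0,\qquad p=1,\dots,q.
\]
So $X_j$ is good for some $j$ and $J$. This contradiction proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Take all $\gamma_j=1$, $U=\C$ and $A(\xi)=(\xi^\beta)_{|\beta|=l}$. For $|\alpha|=l$ we have $\|\xi^\alpha m\|_A\le C(d,l)$, so Theorem \ref{global} gives \eqref{approx}. Multiply the expression inside the modulus in \eqref{approx} by $\frac{l!}{\alpha!}\xi^\alpha|\xi|^{-2l}$ and sum over $\alpha$. This yields
\[
\Big|m(\xi)-\sum_{|\alpha|=|\beta|=l}\frac{l!}{\alpha!}\,\hat\mu_{\alpha\beta}(\xi)\frac{\xi^{\alpha+\beta}}{|\xi|^{2l}}\Big|\le C(d,l)\,\eps .
\]
The sum is uniformly continuous on $\{|\xi|\ge1\}$ and $\eps$ is arbitrary, so $m$ is uniformly continuous there. By Corollary \ref{cor}(b), $m$ is continuous on $\{|\xi|\le2\}$. Hence it is uniformly continuous on $\R^d$. \qed

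\section{Appendix}

\subsection{Proof of Lemmas \ref{basic} and \ref{transfer}}

Let $\mathfrak M$ denote the mean value of an almost periodic function on $\R^d$. We first show that if $\|m\|_A\le1$, then every finite sum over nonzero frequencies satisfies
\begin{equation}\label{mean}
\mathfrak M\Big|\sum_\xi b(\xi)u_\xi e^{i\ip\xi x}\Big|\le\mathfrak M\Big|\sum_\xi a(\xi)u_\xi e^{i\ip\xi x}\Big| .
\end{equation}
Take $\phi$ with $\hat\phi\in C_c^\infty$ and $\|\phi\|_1=1$, and put $\phi_s(x)=s^d\phi(sx)$. As $s\to0$ we have $\|k*\phi_s-\hat k(0)\phi_s\|_1\to0$ for every $k\in L^1$. Near any $\xi\ne0$ the function $m$ agrees with the transform of an integrable function. Therefore
\[
\big\|T_m(\phi_se^{i\ip\xi\cdot}u)-\phi_se^{i\ip\xi\cdot}m(\xi)u\big\|_1\to0,
\]
and the same is true for $A$. Also $\int|\phi_s|g\to\mathfrak Mg$ for almost periodic $g$, by the Riemann--Lebesgue lemma and uniform approximation. Testing the inequality $\|T_mf\|_1\le\|T_Af\|_1$ on $f=\phi_s\sum\rho(\xi)^{-l}u_\xi e^{i\ip\xi\cdot}$ gives \eqref{mean}.

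The inequality in Lemma \ref{basic}(a) is \eqref{mean} for one frequency. Define $L_\xi$ by $a(\xi)u\mapsto b(\xi)u$ on the range of $a(\xi)$ and by zero on its orthogonal complement. In Lemma \ref{basic}(b) we may assume that $t=1$, because $\|t^{-l}m\circ\delta_t\|_A=\|m\|_A$ and the norm of $B$ is invariant under invertible linear substitutions. Then $\theta a\in C_c^\infty$, and the bound for $\theta b$ follows by testing on $\hat f=\theta\rho^{-l}u$.

We turn to Lemma \ref{transfer}. Let $\zeta\in\mathbb Z^n$ have last nonzero coordinate $\zeta_k$. The dilation $\delta_{1/\rho(\xi_{k,J})}$ maps $\xi_{k,J}$ to the unit sphere, and it maps $\xi_{j,J}$, $j<k$, to vectors tending to zero. This gives (a), since $a$ and $\rho$ are uniformly continuous near the sphere. It also shows that $\sum\zeta_j\xi_{j,J}\ne0$ for large $J$. Hence
\[
\mathfrak M\,\Psi(\ip{\xi_{1,J}}x,\dots,\ip{\xi_{n,J}}x)\to\int_{\T^n}\Psi
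\]
for every character $\Psi$ of $\T^n$, and so for every continuous $\Psi$. Write \eqref{mean} for $m_J$, the frequencies $\eta_{\zeta,J}$ and the vectors $u_{\zeta,J}$. Replacing the coefficients by their limits changes both sides by $o(1)$, and (b) follows. \qed

\subsection{Proof of Lemma \ref{weak}}

Here and in the next proof we use the Riesz products
\[
R_r(s)=\prod_{j=1}^r(1+\cos s_j),\qquad R_r^z(s)=Q_zR_r(s)=\prod_{j=1}^r\big(1+\operatorname{Re}(ze^{is_j})\big).
\]
They are probability densities on $\T^r$.

Let $(F,G)$ be an $\mathcal S$-pair on $\T^n$. Place $r$ new variables $s$ before the variables $t$. Then $(R_r(s)F(t),R_r^z(s)G_z(t))$ is an $\mathcal S$-pair, in which $P_k^\pm=0$ for $k\le r$. Put $Z_r(s)=\frac2r\sum_je^{-is_j}$. For every continuous $\Psi:\C\times\T^n\to\D$ the assumption gives
\[
\Big|\int_\D\int_{\T^n}\int_{\T^r}\Psi(Z_r(s),t)R_r^z(s)G_z(t)\,ds\,dt\,d\nu(z)\Big|\le\|F\|_1 .
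\]
With respect to the density $R_r^z$, the variable $Z_r$ has mean $z$ and variance at most $4/r$. Letting $r\to\infty$, we get by dominated convergence
\[
\Big|\int_\D\int_{\T^n}\Psi(z,t)G_z(t)\,dt\,d\nu(z)\Big|\le\|F\|_1 .
\]
The supremum of the left side over $\Psi$ is $\int\|G_z\|_1\,d\nu(z)$. \qed

\subsection{Proof of Lemma \ref{remove}}

For $z\ne0$ we have
\begin{equation}\label{hell}
\int_{\T^r}\sqrt{R_r^z}=c_z^r,\qquad c_z=\int_\T\sqrt{1+|z|\cos s}\,ds<1 .
\end{equation}
In particular $R_r^z\to0$ almost everywhere on $\T^{\mathbb N}$.

(a) Using the balanced step $r$ times, with $P_k^\pm=R_{k-1}/2$, we get the $\mathcal S$-pair
\begin{equation}\label{rieszpair}
F^r=(R_r-1)v_0,\qquad G_z^r=\frac12\sum_{k=1}^r\big(h_0^+(z)e^{is_k}+h_0^-(z)e^{-is_k}\big)R_{k-1}^z .
\end{equation}
The sequence $(G_z^r)_r$ is a martingale, so its $L^1$ norms do not decrease. By admissibility and monotone convergence,
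\begin{equation}\label{two}
\int_\D\sup_r\|G_z^r\|_1\,d\nu(z)\le2 .
\end{equation}
Fix $z$ for which the supremum is finite. If $z=0$, then $G_z^r$ is a sum of $r$ independent copies of a bounded variable with mean zero. By the central limit theorem this variable vanishes, so $h_0^\pm(0)=0$. We put $g(0)=0$.

If $z\ne0$, define $g=g(z)$ and $g'=g'(z)$ by $h_0^\pm(z)=z^\pm(g\pm g')$. Then
\[
G_z^r=g\,(R_r^z-1)+ig'\sum_{k=1}^rV_k,\qquad V_k=\operatorname{Im}(ze^{is_k})R_{k-1}^z .
\]
The reflection $s_k\mapsto-s_k-2\arg z$ changes the sign of $V_k$ and preserves all the other $V_j$. Averaging over all choices of signs, we obtain
\[
\Big\|\sum_{k\le r}V_k\Big\|_1\ge\Big\|\max_{k\le r}|V_k|\Big\|_1 .
\]
Now $V_k\to0$ almost everywhere, while $\|V_k\|_1=2|z|/\pi$ for all $k$. So $\sup_k|V_k|$ is not integrable, and the right side tends to infinity. This forces $g'=0$. Finally $\|R_r^z-1\|_1=2\int(1-R_r^z)_+\to2$, so \eqref{two} gives $\|g\|_{L^1(\nu)}\le1$.

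(b) Every pair for the new set of steps has the form
\[
F'=F-\varphi v_0,\qquad G'_z=G_z-g(z)Q_z\varphi,\qquad\varphi=\ip F{v_0},
\]
where $(F,G)$ is an $\mathcal S$-pair on some $\T^n$. Note that $\varphi\in\mathcal P_n$ has mean zero.

Fix $\tau>0$ and positive integers $M,r$. Take $M$ consecutive groups of variables. Each group consists of $n$ variables $t$ followed by $r$ variables $s$. A superscript $(j)$ means that a function is evaluated at the variables of the $j$-th group. Put
\[
W_0=1,\qquad W_j=W_{j-1}\,(1+\tau\varphi^{(j)})\,R_r^{(j)} .
\]
We build an $\mathcal S$-pair $(\mathbf F,\mathbf G)$ as follows. In the variables $t$ of the $j$-th group we use the steps of $(F,G)$, with their polynomials multiplied by $\tau W_{j-1}$. In the variables $s$ of that group we use the steps of \eqref{rieszpair}, with their polynomials multiplied by $W_{j-1}(1+\tau\varphi^{(j)})$. Each of these factors depends only on earlier variables and has degree at most one in each of them, so this is an $\mathcal S$-pair. By (a), $G_z^r=g(z)(R_r^z-1)$. Since
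\[
W_j-W_{j-1}=W_{j-1}\big(\tau\varphi^{(j)}+(1+\tau\varphi^{(j)})(R_r^{(j)}-1)\big),
\]
the terms in the direction $v_0$ telescope, and we get
\begin{align*}
\mathbf F&=(W_M-1)v_0+\tau\sum_{j=1}^MW_{j-1}(F')^{(j)},\\
\mathbf G_z&=g(z)(Q_zW_M-1)+\tau\sum_{j=1}^MY_{j,z},\qquad Y_{j,z}=(Q_zW_{j-1})\,(G'_z)^{(j)} .
\end{align*}

The function $Q_z\varphi$ has mean zero, and $|1+w|\le1+\operatorname{Re}w+|w|^2/2$ for $w\in\C$. Hence $1\le\|1+\tau Q_z\varphi\|_1\le1+\tau^2\|\varphi\|_2^2/2$. So for all $z\in\D$ and $j\le M$,
\[
1\le\|Q_zW_j\|_1\le\Gamma:=\exp(M\tau^2\|\varphi\|_2^2/2).
\]
The admissibility of $\mathcal S$ and the bound $\|g\|_{L^1(\nu)}\le1$ now give
\begin{equation}\label{upper}
\tau\int_\D\Big\|\sum_{j=1}^MY_{j,z}\Big\|_1d\nu(z)\le2(\Gamma+1)+\tau M\Gamma\|F'\|_1 .
\end{equation}
The right side does not depend on $r$.

We show that for $z\ne0$ and large $r$ the functions $Y_{j,z}$ are almost disjointly supported. Let $S=\{R_r^z>1\}\subset\T^r$. By \eqref{hell}, the measure of $S$ is at most $c_z^r$, and $\int_SR_r^z\ge1-c_z^r$. Let $\Omega_j$ be the set where $s^{(1)},\dots,s^{(j-1)}\in S$ and $s^{(j)}\notin S$. These sets are disjoint. The function $|Y_{j,z}|$ is the product of $R_r^z(s^{(1)})\cdots R_r^z(s^{(j-1)})$ and a function of the variables $t$. Therefore
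\[
\int_{\Omega_j}|Y_{j,z}|\ge(1-c_z^r)^M\|Y_{j,z}\|_1 .
\]
Splitting each $Y_{j,z}$ into its parts on and off $\Omega_j$, we obtain
\[
\Big\|\sum_jY_{j,z}\Big\|_1\ge\big(2(1-c_z^r)^M-1\big)\sum_j\|Y_{j,z}\|_1 .
\]
Moreover $\|Y_{j,z}\|_1\ge\|G'_z\|_1$. Let $r\to\infty$ in \eqref{upper}. Since $\nu(\{0\})=0$, Fatou's lemma gives
\[
\int_\D\|G'_z\|_1\,d\nu(z)\le\frac{2(\Gamma+1)}{\tau M}+\Gamma\|F'\|_1 .
\]
Take $\tau=M^{-2/3}$ and let $M\to\infty$. Then $\Gamma\to1$ and $\tau M\to\infty$, which proves (b). \qed

\subsection{Proof of Proposition \ref{sharp}}

A multiplier on $\dot W^1_1$ is also a multiplier on $\dot W^l_1$, as one sees by applying it to the derivatives of order $l-1$.

(a) The obstruction comes from the Sobolev embedding in the plane, an idea that goes back to Kislyakov \cite{Ki}. Write $x=(x',x'')\in\R^2\times\R^{d-2}$. Take nonzero real functions $\phi_1\in C_c^\infty(\{1<|x'|<2\})$ and $\phi_2\in C_c^\infty(\R^{d-2})$, the latter being omitted if $d=2$. Put
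\[
k_j(x)=e^{i2^j|x'|^2}\phi_1(x')\phi_2(x''),\qquad k(x)=\sum_{j\ge1}j^{-1}k_j(x-10je_1),\qquad m=\hat k .
\]
The transform of $e^{i\lambda|x'|^2}$ on $\R^2$ has constant modulus $\pi/\lambda$, so $|\hat k_j(\xi)|\le C2^{-j}|\hat\phi_2(\xi'')|$. In particular $m$ is bounded and continuous. Unless $2^j\le|\xi'|\le5\cdot2^j$, integration by parts gives $|\hat k_j(\xi)|\le C(2^j+|\xi'|)^{-2}|\hat\phi_2(\xi'')|$. Hence $\sum_j|\xi||\hat k_j(\xi)|\le C(1+|\xi''|)|\hat\phi_2(\xi'')|$. By Plancherel's theorem, Minkowski's inequality and the Sobolev inequality in $\R^2$,
\[
\Big(\sum_j\|\nabla k_j*f\|_2^2\Big)^{1/2}\le C\sup_{\xi''}\|\hat f(\cdot,\xi'')\|_2\le C\int\|f(\cdot,x'')\|_2\,dx''\le C\|\nabla f\|_1 .
\]

Put $\Sigma(f)=\sum_jj^{-1}\|\nabla k_j*f\|_1$. If $f$ is supported in a ball of radius one, then the Cauchy--Schwarz inequality, in $x$ and in $j$, gives $\Sigma(f)\le C\|\nabla f\|_1$. By a partition of unity, $\Sigma(f)\le C(\|f\|_1+\|\nabla f\|_1)$ for all Schwartz functions $f$. Fix $\phi\in C_c^\infty$ with integral one. Then $\|f-\phi*f\|_1\le C\|\nabla f\|_1$ and $\|k_j*\phi\|_1\le C\|k_j*\phi\|_2\le C2^{-j}$. Writing $f=(f-\phi*f)+\phi*f$, we get $\Sigma(f)\le C\|\nabla f\|_1$. So $m$ is a multiplier on $\dot W^1_1$.

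If \eqref{approx} held with $\eps=0$, then $\partial_1^lk$ would be a sum of derivatives of order $l$ of bounded measures. Thus $|\int k\,\partial_1^lf|\le C\|\nabla^lf\|_\infty$ for all test functions $f$. Take
\[
f=\sum_{j\le n}f_j(\cdot-10je_1),\qquad f_j(x)=2^{-jl}x_1^l\,\overline{k_j(x)} .
\]
The summands have disjoint supports, so $\|\nabla^lf\|_\infty$ is bounded uniformly in $n$. On the other hand,
\[
\int k_j\,\partial_1^lf_j=(-2i)^l\int x_1^{2l}\phi_1^2\phi_2^2+O(2^{-j}).
\]
So $|\int k\,\partial_1^lf|$ grows like $\log n$, a contradiction.

\smallskip
For (b) and (c), fix $\phi$ with $\hat\phi\in C_c^\infty(\{|\xi|<1\})$ and $\hat\phi(0)=1$. For a rapidly growing sequence $n_k\in\mathbb Z^d$ put
\[
\Delta_k^\pm=\mathscr F\Big(\tfrac12\phi(x)e^{\pm i\ip{n_k}x}\prod_{j<k}(1+\cos\ip{n_j}x)\Big),\qquad\Delta_k=\Delta_k^++\Delta_k^- .
\]
The function $\Delta_k^\pm$ is the translate by $\pm n_k$ of a test function determined by $n_1,\dots,n_{k-1}$. So we may assume that the supports are disjoint and form a locally finite family. We have $\Delta_k^+(n_j+n_k)=1/4$ for $j<k$. The Riesz products are nonnegative and periodic with mean one, so their products with $\phi$ are bounded in $L^1$. Hence $\sum_k\Delta_k=\hat\mu$ for a bounded measure $\mu$.

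We shall use the classical double limit property of $B$. If $\varphi\in B$, then $\varphi(n_j+n_k)$ is the inner product of the $j$-th and $k$-th terms of two bounded sequences in a Hilbert space. By weak compactness its two iterated limits exist and agree along suitable subsequences of odd $j$ and even $k$.

(b) Let $n_k=\lambda_ke_1$ for odd $k$ and $n_k=\lambda_ke_2$ for even $k$, and put $m=\sum_{k\text{ odd}}\Delta_k$. Choosing $\lambda_k$ large in turn, we ensure that $\|(\xi_p/\xi_1)\Delta_k\|_B\le2^{-k}$ for odd $k$ and $p\ge2$, and that $\|(\xi_1/\xi_2)\Delta_k\|_B\le2^{-k}$ for even $k$. The identities
\[
\xi_1m=\xi_1\hat\mu-\xi_2\sum_{k\text{ even}}\frac{\xi_1}{\xi_2}\Delta_k,\qquad\xi_pm=\xi_1\sum_{k\text{ odd}}\frac{\xi_p}{\xi_1}\Delta_k\quad(p\ge2)
\]
show that $m$ is a multiplier on $\dot W^1_1$. For odd $j$ and even $k$, the value $m(n_j+n_k)$ is $1/4$ if $j>k$ and $0$ if $j<k$. By the double limit property, the uniform distance from $m$ to $B$ is at least $1/8$.

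(c) Here $\gamma=(1,2)$ and $l=2$. Let $n_k=(\lambda_k,\lambda_k^2)$ and $m=\xi_1^2\sum_{k\text{ odd}}\Delta_k^+$. Choose $\lambda_k\ge100\lambda_{k-1}$ so large that $\|(\xi_2/\xi_1^2\mp1)\Delta_k^\pm\|_B\le2^{-k}$ and that $\lambda_k/2<\xi_1<2\lambda_k$ on the support of $\Delta_k^+$. Then
\[
2\xi_1^2\sum_k\Delta_k^+=(\xi_1^2+\xi_2)\hat\mu+\xi_1^2\varphi_0\qquad\text{with }\varphi_0\in B .
\]
So $m_0=\xi_1^2\sum_k\Delta_k^+$ belongs to $\mathscr M(A)$. For fixed $x_2$ the function $T_{m_0}f(\cdot,x_2)$ has positive spectrum, so its norms in $H^1(\R)$ and $L^1(\R)$ are comparable. Take $\psi\in C_c^\infty((1/4,4))$ equal to $1$ on $[1/2,2]$. Then $m=m_0\sum_{k\text{ odd}}\psi(\xi_1/\lambda_k)$, and the last sum is a multiplier on $H^1(\R)$. Hence $m\in\mathscr M(A)$.

Suppose that $|m-\xi_1^2\hat\mu_1-\xi_2\hat\mu_2|\le\eps\rho^2$. Consider $\xi=n_j+n_k$ with $j$ odd and $k$ even. As $\max(j,k)\to\infty$, we have $\xi_2/\xi_1^2\to1$ and $\rho^2/\xi_1^2\to\rho(1,1)^2<2$. Along suitable subsequences, the common iterated limit of $(\hat\mu_1+\hat\mu_2)(n_j+n_k)$ is therefore within $2\eps$ of both $1/4$ and $0$. This is impossible for $\eps<1/16$. \qed

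\begin{thebibliography}{99}

\bibitem{BP} A. Bonami and S. Poornima, \emph{Nonmultipliers of the Sobolev spaces $W^{k,1}(\R^n)$}, J. Funct. Anal. 71 (1987), 175--181.

\bibitem{Cu} E. Curc\u a, \emph{On the continuity of Fourier multipliers on $\dot W^{l,1}(\R^d)$ and $\dot W^{l,\infty}(\R^d)$}, J. Funct. Anal. 283 (2022), no. 6.

\bibitem{CW} E. Curc\u a and M. Wojciechowski, \emph{Nonexistence of Henkin type projections via a Wiener theorem for multipliers}, arXiv:2604.23161.

\bibitem{GM} C. C. Graham and O. C. McGehee, \emph{Essays in Commutative Harmonic Analysis}, Springer, 1979.

\bibitem{KSW} K. Kazaniecki, D. M. Stolyarov and M. Wojciechowski, \emph{Anisotropic Ornstein noninequalities}, Anal. PDE 10 (2017), 351--366; arXiv:1505.05416.

\bibitem{KW} K. Kazaniecki and M. Wojciechowski, \emph{On the continuity of Fourier multipliers on the homogeneous Sobolev spaces $\dot W^1_1(\R^d)$}, Ann. Inst. Fourier 66 (2016), 1247--1260.

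\bibitem{KW2} K. Kazaniecki and M. Wojciechowski, \emph{On Bernstein type quantitative estimates for Ornstein non-inequalities}, arXiv:2206.13666.

\bibitem{KK} B. Kirchheim and J. Kristensen, \emph{On rank one convex functions that are homogeneous of degree one}, Arch. Ration. Mech. Anal. 221 (2016), 527--558.

\bibitem{Ki} S. V. Kislyakov, \emph{Sobolev imbedding operators and the nonisomorphism of certain Banach spaces}, Funct. Anal. Appl. 9 (1975), 290--294.

\bibitem{La} R. Lata\l a, \emph{$L_1$-norm of combinations of products of independent random variables}, Israel J. Math. 203 (2014), 295--308.

\bibitem{dLM} K. de Leeuw and H. Mirkil, \emph{A priori estimates for differential operators in $L_\infty$ norm}, Illinois J. Math. 8 (1964), 112--124.

\bibitem{Or} D. Ornstein, \emph{A non-inequality for differential operators in the $L_1$ norm}, Arch. Rational Mech. Anal. 11 (1962), 40--49.

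\bibitem{Po} S. Poornima, \emph{On the Sobolev spaces $W^{k,1}(\R^n)$}, Harmonic Analysis (Cortona, 1982), Lecture Notes in Math. 992, Springer, 1983, 161--173.

\bibitem{St} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

\bibitem{Wo} M. Wojciechowski, \emph{On the strong type multiplier norms of rational functions in several variables}, Illinois J. Math. 42 (1998), 582--600.

\end{thebibliography}

\end{document}
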